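\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\title{Contractible topological symplectic manifolds are smoothable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A topological symplectic manifold is a manifold with an atlas whose transition maps are locally $C^0$-limits of symplectic embeddings. We prove, in every dimension, that a contractible topological symplectic manifold has a compatible smooth symplectic structure. In particular every topological symplectic structure on $\R^{2n}$ can be smoothed. The smoothing may be prescribed near a point, and it is then unique up to symplectomorphism. It follows that any topological symplectic structure on a sphere can be smoothed away from one point. These results come from a homotopy principle for codimension-zero symplectic immersions in the $C^0$ category, whose proof requires no isotopy extension theorem for symplectic homeomorphisms.
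\end{abstract}
\maketitle

\section{Introduction}

According to the theorem of Eliashberg and Gromov, a diffeomorphism that can be uniformly approximated by symplectomorphisms is itself symplectic. This makes it reasonable to define symplectic structures on manifolds that have no differentiable structure. We use the local definition, for which see \cite{HLS}, \cite{BO}. A local homeomorphism between smooth symplectic manifolds is a \textbf{$C^0$-symplectic immersion} if each point has a neighborhood on which it is a uniform limit of smooth symplectic embeddings. It is a \textbf{symplectic homeomorphism} if it is also bijective. Compositions and local inverses of $C^0$-symplectic immersions are again $C^0$-symplectic. A \textbf{topological symplectic manifold} is a topological manifold with a maximal atlas of charts into the standard $\R^{2n}$ whose transition maps are symplectic homeomorphisms, and the two preceding notions make sense for such manifolds. A \textbf{smoothing} is a smooth symplectic structure whose Darboux charts belong to the atlas. Unless we say otherwise, manifolds are Hausdorff, second countable, without boundary, and of dimension $2n\geq 2$.

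The first thing that one would like to know about these objects is whether they differ from smooth symplectic manifolds.

\begin{question}\label{mainq}
Which topological symplectic manifolds have smoothings? In particular, does every topological symplectic structure on $\R^{2n}$ have one?
\end{question}

For closed manifolds the best known form of this problem is Hofer's question whether a sphere of dimension at least four can carry a topological symplectic structure (see \cite{BO}). Cristofaro-Gardiner and Zhang \cite{CGZ} have shown that a topological symplectic atlas determines a bi-Lipschitz structure. We know of no earlier result in dimension four or more that produces a compatible smooth symplectic structure, even on Euclidean space.

The corresponding problem for ordinary topological manifolds can be approached through immersion theory, as was done by Lees \cite{Lees} and Lashof \cite{Lash}. A contractible manifold immerses in the Euclidean space of the same dimension, and the immersion pulls back a smooth structure. That theory rests on the isotopy extension theorem for topological embeddings (see \cite{EK}), and no such tool is available for symplectic homeomorphisms. Nor can one simply replace the transition maps by smooth approximations, since these will not satisfy the cocycle condition. We show that the conclusion holds nevertheless.

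\begin{theorem}\label{main}
Let $V$ be a contractible topological symplectic manifold of dimension $2n$, and let $p\in V$.
\begin{itemize}
\item[(i)] Each chart around $p$ agrees near $p$ with a $C^0$-symplectic immersion $V\to\R^{2n}$. Thus $V$ has a smoothing, and this can be chosen to agree near $p$ with any given smoothing of a neighborhood of $p$.
\item[(ii)] Two smoothings of $V$ that agree near $p$ are symplectomorphic.
\item[(iii)] Given any two smoothings of $V$, every compact subset of the first has a neighborhood that embeds symplectically in the second.
\end{itemize}
\end{theorem}

Nothing is assumed here about the topology or the symplectic geometry of $V$ at infinity. Parts (i) and (ii) are special cases of the next two theorems. Say that a compact subset $Z\subset V$ \textbf{dominates} $V$ if the identity of $V$ is homotopic to a map with image in $Z$. For instance a point dominates a contractible manifold, and the interior of a compact manifold with boundary is dominated by a compact set.

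\begin{theorem}\label{immthm}
Let $f\co V\to M$ be a $C^0$-symplectic immersion of topological symplectic manifolds, where $V$ is connected, noncompact, and dominated by a compact set. If $f$ is homotopic, as a continuous map, to a map with image in an open set $W\subset M$, then there is a $C^0$-symplectic immersion $V\to W$. If the homotopy is stationary near a point $p$, this immersion can be taken to agree with $f$ near $p$.
\end{theorem}

We will call a $C^0$-symplectic immersion between smooth symplectic manifolds \emph{smooth} on an open set if it is a smooth symplectic immersion there.

\begin{theorem}\label{strthm}
Let $\phi\co V\to V'$ be a symplectic homeomorphism between connected noncompact smooth symplectic manifolds, and suppose that $\phi$ is smooth near a compact set that dominates $V$. Fix a complete Riemannian distance $d$ on $V'$. Then for every continuous function $\ep\co V\to(0,1)$ there is a symplectomorphism $\Phi\co V\to V'$ with $d(\Phi(x),\phi(x))\leq\ep(x)$ for all $x\in V$.
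\end{theorem}

Theorem \ref{immthm} also bears on Question \ref{mainq} for manifolds that are not contractible.

\begin{cor}\label{closedcor}
Let $M$ be a connected topological symplectic manifold of dimension $2n$.
\begin{itemize}
\item[(i)] If $M$ is aspherical then its universal cover has a smoothing.
\item[(ii)] If $M$ is a homotopy $2n$-sphere then the complement of any point has a smoothing.
\item[(iii)] If $M$ is closed and $k$-connected, with $1\leq k\leq 2n-1$, then the complement of the codimension-$(k+1)$ skeleton of any PL triangulation of $M$ has a smoothing.
\item[(iv)] If $M$ is noncompact and is dominated by a compact set with a smoothable neighborhood, then $M$ has a smoothing.
\end{itemize}
\end{cor}

\begin{remark}
We do not settle Question \ref{mainq} for closed manifolds. Our construction disposes of small balls by pushing them toward infinity, so it cannot reach the last point in Corollary \ref{closedcor}(ii). What that statement shows is that Hofer's question is a question about one isolated singularity. Namely, $S^{2n}$ has a topological symplectic structure if and only if some smooth symplectic manifold homeomorphic to $\R^{2n}$ has its end symplectically homeomorphic to the end of $\R^{2n}\setminus\{0\}$ at the origin.
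\end{remark}

\begin{remark}
Theorem \ref{strthm} is a symplectic counterpart of Connell's theorem \cite{Con} that stable homeomorphisms of high-dimensional Euclidean spaces can be approximated by PL homeomorphisms. Smoothness near a point plays the role of stability. We do not know whether the hypothesis at $p$ can be removed from Theorem \ref{main}(ii). Part (iii) is what we can prove without it.
\end{remark}

\subsection{Outline of the paper}

Section \ref{coilsect} is concerned with smooth symplectic manifolds. Its main result, Proposition \ref{coil}, says that whenever a set can be carried into an open set by a compactly supported smooth isotopy, it can also be carried there by a regular homotopy of symplectic immersions. Volume and capacities are no obstacle, because an immersion can store any amount of area by winding many times around a small annulus. This kind of flexibility of symplectic immersions goes back to Gromov \cite[Section 3.4.2]{Gr}. We give an elementary proof of the version that we need.

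Proposition \ref{coil} can be applied in one chart at a time, and in Section \ref{compsect} we apply it in this way to topological symplectic manifolds. There we follow a given homotopy by local homeomorphisms that are \emph{not} symplectic, using the holonomic approximation theorem of \cite{EM}, at the price of deleting some balls from the domain. Proposition \ref{coil} then serves both to correct these maps to symplectic ones and to avoid the deleted balls. All of the modifications are smooth in some chart, which is why isotopies of homeomorphisms never need to be extended. The section ends with the proofs of Theorem \ref{immthm}, Theorem \ref{main}(i), and Corollary \ref{closedcor}.

Section \ref{strsect} deals with uniqueness. We consider the property that a $C^0$-symplectic immersion becomes smooth near a given compact set after an arbitrarily small change of coordinates. We show that this property is unaffected by precomposition with a symplectomorphism of small support, and therefore by the regular homotopies of Section \ref{compsect}. Since these homotopies carry a compact set into the region where $\phi$ is already smooth, Theorem \ref{strthm} and the rest of Theorem \ref{main} follow.

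Throughout, $\Op(K)$ denotes an open neighborhood of $K$, which may be shrunk from one occurrence to the next.

\section{Coiling}\label{coilsect}

In this section all manifolds and maps are smooth.

\begin{dfn}
An \textbf{exact regular homotopy} is a smooth path $j_t\co U\to (X,\omega)$, $t\in[0,1]$, of symplectic immersions between manifolds of the same dimension, together with a smooth path of functions $H_t\co U\to\R$ such that
\[ \omega(\partial_tj_t,dj_t(\cdot))=dH_t. \]
We call the $H_t$ its Hamiltonians.
\end{dfn}

Such a homotopy is stationary on any open set where all of its Hamiltonians vanish. Exact regular homotopies can be concatenated, after reparametrizing time, and they can be composed on either side with a fixed symplectic immersion.

We start with the two-dimensional model.

\begin{lemma}\label{tongue}
Let $0<\delta<a$ and $R=[-a,a]\times[0,a]$. There is an exact regular homotopy $f_t\co R\to[-\frac32a,\frac32a]^2$, for the form $dx\wedge dy$, such that $f_0$ is the inclusion, the Hamiltonians vanish on $\{y\leq\delta/2\}$, and $f_1(R)\subset\{y<\delta\}$.
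\end{lemma}

\begin{proof}
Extend the inclusion of $R$ to an orientation-preserving immersion
\[ \iota\co[-a,a]\times[0,\ell]\to[-\tfrac32a,\tfrac32a]^2 \]
of a longer strip, which narrows, bends down into $\{y<0\}$, and then runs many times around a small annulus there. With enough turns, the Jacobian of $\iota$ has integral greater than $a$ over the portion of each segment $\{x\}\times[0,\ell]$ that runs around the annulus.

Choose a smooth path of increasing embeddings $\sigma_t\co\R\to\R$ with $\sigma_0=\mathrm{id}$, $\sigma_t(y)\leq y$, $\sigma_t(y)=y$ for $y\leq\delta/2$, and $\sigma_1<\delta$. Let $\iota_t=(\mathrm{id}\times\sigma_t)\circ\iota$, and let $\rho_t>0$ be its Jacobian. Since the annulus is not moved, $\int_0^\ell\rho_t(x,s)\,ds>a$ for all $x$ and $t$. Hence the equation
\[ \int_0^{Y_t(x,y)}\rho_t(x,s)\,ds=y \]
defines smooth functions $Y_t\co R\to[0,\ell]$. The map $f_t(x,y)=\iota_t(x,Y_t(x,y))$ has Jacobian $1$. It is the inclusion when $t=0$ or $y\leq\delta/2$, and $f_1(R)\subset\{y<\delta\}$. The one-form $(dx\wedge dy)(\partial_tf_t,df_t(\cdot))$ is closed, so it has a primitive on $R$ that vanishes on the connected set $\{y\leq\delta/2\}$.
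\end{proof}

\begin{prop}\label{coil}
Let $X$ be a symplectic manifold, $K\subset X$ a closed subset, and $\{g_t\}_{t\in[0,1]}$ a compactly supported smooth isotopy of $X$, not necessarily symplectic, with $g_0=\mathrm{id}$. Let $N$ be an open set containing $g_1(K)$. Then there is an exact regular homotopy $j_t\co\Op(K)\to X$, with Hamiltonians vanishing outside a compact subset of $X$, such that $j_0$ is the inclusion and $j_1$ has image in $N$.
\end{prop}

\begin{proof}
For closed sets $D,D'\subset X$, write $D\prec D'$ if for every open $N'\supset D'$ there is an exact regular homotopy of $\Op(D)$, with Hamiltonians vanishing outside a compact subset of $X$, from the inclusion to a map into $N'$. This relation is transitive. Indeed, given a homotopy $j'_t$ defined on an open set $U'\supset D'$, choose $j_t$ on $\Op(D)$ so that $j_1$ maps into $U'$, and follow $j_t$ by $j'_t\circ j_1$.

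We first show that $D\prec D'$ in the following situation:
\begin{itemize}
\item[$(*)$] there is a Darboux chart with image $(-2a,2a)^{2n}$ in which $D'$ is given by $\{y_1\leq0\}$, and $D\setminus D'$ is contained in the smaller box $(-a,a)^{2n}$.
\end{itemize}
Given $N'\supset D'$, choose $\delta<a$ so small that $[-\frac32a,\frac32a]^{2n}\cap\{y_1<\delta\}$ is contained in $N'$. Let $U'\subset N'$ be a neighborhood of $D'$ that meets $[-a,a]^{2n}$ only within $\{y_1<\delta/2\}$, and let $P=(-a,a)^{2n}\cap\{y_1>0\}$. Then $U'\cup P$ is a neighborhood of $D$. Define $j_t$ to be the identity on $U'$ and to be $f_t\times\mathrm{id}$ on $P$, where $f_t$ is the homotopy of Lemma \ref{tongue} in the variables $(x_1,y_1)$. These definitions agree on $U'\cap P$, the Hamiltonians extend by zero over $U'$, and $j_1$ has image in $N'$.

Now choose a closed codimension-zero submanifold with boundary $D$ such that $K\subset D\subset g_1^{-1}(N)$, and put $D_t=g_t(D)$. It is enough to prove that $D_0\prec D_1$. By transitivity and the compactness of $[0,1]$, we need only show for each fixed $t$ that $D_{t'}\prec D_{t''}$ whenever $t'$ and $t''$ are close to $t$.

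Around any $q\in\partial D_t$ there is a Darboux chart with image $(-3a,3a)^{2n}$, for some $a>0$, in which $D_t=\{y_1\leq0\}$. A domain that is $C^\infty$-close to $D_t$ has the form $\{y_1\leq u(x_1,z)\}$ there, with $z=(x_2,\ldots,y_n)$ and $u$ small. If $\theta^{x_1}$ is the Hamiltonian flow of $u$ in the variable $z$, with $x_1$ as time and with the appropriate sign, then
\[ (x_1,y_1,z)\mapsto\bigl(x_1,\;y_1+u(x_1,\theta^{x_1}(z)),\;\theta^{x_1}(z)\bigr) \]
is symplectic, is close to the identity, and takes $\{y_1\leq 0\}$ to this domain. So $q$ has a neighborhood $O_q$ with the following property: every domain sufficiently $C^\infty$-close to $D_t$ is given by $\{y_1\leq0\}$ in some Darboux box $(-2a,2a)^{2n}$ whose smaller box $(-a,a)^{2n}$ contains $O_q$.

For $t',t''$ near $t$, the boundaries of $D_{t'}$ and $D_{t''}$ are the graphs, in a tubular neighborhood of $\partial D_t$, of $C^\infty$-small functions $u',u''$ supported in a fixed compact subset of $\partial D_t$. Fix smooth functions $\chi_1,\ldots,\chi_l$ on $\partial D_t$ that sum to $1$ on this compact set, each with compact support in some $O_q$. The graphs of the functions
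\[ u'+(\chi_1+\cdots+\chi_i)(u''-u'),\qquad i=0,\ldots,l, \]
bound a chain of domains leading from $D_{t'}$ to $D_{t''}$. When $t'$ and $t''$ are close enough to $t$, each consecutive pair in this chain satisfies $(*)$. Hence $D_{t'}\prec D_{t''}$.
\end{proof}

\section{Compression and the existence of smoothings}\label{compsect}

We now pass to topological symplectic manifolds. Call a closed subset $A$ of a manifold $V$ \textbf{full} if no component of $V\setminus A$ has compact closure in $V$. If $V$ is connected and noncompact, then the empty set and all one-point sets are full. Most of this section is devoted to the following statement. Its last sentence will be needed only in Section \ref{strsect}.

\begin{prop}\label{compress}
Let $f\co V\to M$ be a $C^0$-symplectic immersion of topological symplectic manifolds, let $K\subset V$ be compact, let $A\subset V$ be closed and full, and let $W\subset M$ be open. Suppose that $f$ is homotopic, relative to a neighborhood of $A$, to a continuous map that sends $K$ into $W$. Then there is a $C^0$-symplectic immersion $j\co\Op(K)\to W$ that agrees with $f$ near $A$. If $V$, $M$ and $f$ are smooth, then $j$ can be taken to be smooth, and to be joined to $f|_{\Op(K)}$ by an exact regular homotopy whose Hamiltonians vanish near $A$.
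\end{prop}

Here and below, ``near $A$'' means on a neighborhood, independent of time, of the intersection of $A$ with the domain of the map in question. We refer to the situation of the last sentence as \emph{the smooth case}. In that case all charts are understood to be smooth Darboux charts, and all local homeomorphisms to be local diffeomorphisms.

Fix $V$, $M$ and $A$ as in the proposition. A local homeomorphism $h\co O\to M$, with $O\subset V$ open, pulls back the atlas of $M$ to a topological symplectic structure on $O$. We call this the \emph{$h$-structure}; it need not be the one inherited from $V$. If $C\subset M$ is the domain of a chart, then $h$ and this chart give $h^{-1}(C)$ a smooth symplectic structure, which is a smoothing of the $h$-structure. Smoothness in $h^{-1}(C)$ will always refer to this structure.

\begin{dfn}
A \textbf{sheet} is a pair $(K,h)$ in which $K\subset V$ is compact and $h\co\Op(K)\to M$ is a local homeomorphism. We write $(K,h)\prec(K',h')$ if, for every neighborhood $N'$ of $K'$ in the domain of $h'$, there is a map $r\co\Op(K)\to N'$ that is the identity near $A$ and is a $C^0$-symplectic immersion from the $h$-structure to the $h'$-structure. In the smooth case we require also that $r$ be smooth, and that $h$ be joined to $h'\circ r$ by an exact regular homotopy, for the form $h^*\omega$, whose Hamiltonians vanish near $A$.
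\end{dfn}

This relation is transitive, by the same argument as in the proof of Proposition \ref{coil}. It is also clear that $(K,h)\prec(K',h)$ if $K\subset K'$.

\begin{lemma}\label{moves}
Let $(K,h)$ be a sheet and let $C\subset M$ be the domain of a chart.
\begin{itemize}
\item[(a)] If $g$ is the time-one map of a smooth isotopy with compact support in $h^{-1}(C)\setminus A$, then $(K,h)\prec(g(K),h)\prec(K,h\circ g)$.
\item[(b)] Let $h_t\co O\to M$ be a path of local homeomorphisms of a neighborhood $O$ of $K$, with $h_0=h$. Suppose that it is stationary outside a closed subset $E$ of $O$, and that on some open set $\Omega$ with $E\subset\Omega\subset h^{-1}(C)\setminus A$ it is a smooth path of smooth immersions into $C$. Then $(K,h_0)\prec(K,h_1)$.
\item[(c)] If $\Delta_1,\ldots,\Delta_l\subset K$ are disjoint closed $2n$-balls that are smoothly embedded in $h^{-1}(C)\setminus A$, then $(K,h)\prec(K\setminus\bigcup_\nu\Int\Delta_\nu,\,h)$.
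\end{itemize}
\end{lemma}

\begin{proof}
For (a), let $N'$ be a neighborhood of $g(K)$, and apply Proposition \ref{coil} in the smooth symplectic manifold $X=h^{-1}(C)\setminus A$ to the sets $K\cap X$ and $N'\cap X$. The resulting maps $j_t$ are the identity outside a compact subset of $X$, so they extend by the identity to a neighborhood of $K$. Then $r=j_1$ gives the first relation, with $h\circ j_t$ as the homotopy in the smooth case. For the second relation take $r=g^{-1}$.

For (b), note that all of the $h_t$ induce the same differentiable structure on $\Omega$. If $|s-t|$ is small, then on a fixed neighborhood of the compact set $K\cap E$ we can write $h_s=h_t\circ\gamma_s$, where $\gamma_s$ is a smooth path of embeddings with $\gamma_t=\mathrm{id}$. Each $\gamma_s$ is the identity outside $E$. Multiply the vector field generating $\gamma_s$ by a cutoff function that equals $1$ near $K\cap E$. This gives a compactly supported smooth isotopy $g_s$ of $\Omega$ such that $h_s=h_t\circ g_s$ near $K$ for $|s-t|$ small. So $(K,h_t)\prec(K,h_s)$ by (a). The bound needed on $|s-t|$ is uniform in $t$, and (b) follows by transitivity.

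For (c), let $N'$ be a neighborhood of $K\setminus\bigcup\Int\Delta_\nu$, so that $N=N'\cup\bigcup\Delta_\nu$ is an open neighborhood of $K$. No component $Y$ of $N\setminus A$ is contained in $K$. For if it were, the closure of $Y$ would be a compact subset of $N$, and $Y$ would be both open and closed in $V\setminus A$, contradicting the fullness of $A$.

Let $\Gamma$ be the group generated by the maps $g$ as in (a), for all choices of chart, whose isotopies are supported in $N$. The orbits of $\Gamma$ on $l$-tuples of distinct points of $N\setminus A$ are open, and so are unions of components of the space of such tuples. Since $\dim V\geq2$, the previous paragraph then shows that some element of $\Gamma$ moves the centers of all of the $\Delta_\nu$ out of $K$. Precomposing it with an element that shrinks each $\Delta_\nu$ toward its center, we obtain $\gamma\in\Gamma$ with $\gamma(\bigcup\Delta_\nu)\cap K=\varnothing$. Thus
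\[ \gamma^{-1}(K)\subset N\setminus\bigcup_\nu\Delta_\nu\subset N'. \]
Repeated use of (a) gives $(K,h)\prec(\gamma^{-1}(K),h)$, and this supplies the required map into $N'$.
\end{proof}

The only substantial outside result that we use is the holonomic approximation theorem. The following is the relative version of \cite[Theorem 3.1.1]{EM} for $1$-jets, applied to the codimension-one skeleton.

\begin{theorem}[Eliashberg--Mishachev]\label{holon}
Let $E$ be a compact Riemannian manifold with boundary, and let $E'$ be the codimension-one skeleton of a smooth triangulation of $E$. Let $b\co E\to\R^q$ be a smooth map, and let $\beta$ be a smooth $\R^q$-valued one-form on $E$ with $\beta=db$ near $\partial E$. Then for each $\eta>0$ there are a diffeomorphism $\kappa$ of $E$ that moves points by less than $\eta$ and is the identity near $\partial E$, and a smooth map $b'\co\Op(\kappa(E'))\to\R^q$ that equals $b$ near $\partial E$, such that $|b'-b|<\eta$ and $|db'-\beta|<\eta$.
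\end{theorem}

\begin{proof}[Proof of Proposition \ref{compress}]
Let $F\co V\times[0,1]\to M$ be the given homotopy, which is stationary on an open set $U_A\supset A$. Choose a compact neighborhood $L$ of $K$ with $F(L\times\{1\})\subset W$. Choose also a continuous function $\tau\co V\to[0,1]$ that has compact support in $V\setminus A$ and equals $1$ on $L\setminus U_A$. Using a fine partition of unity, write $\tau$ as a finite sum of nonnegative functions with small supports and small maxima. Let $0=\tau_0\leq\cdots\leq\tau_m=\tau$ be the partial sums, and put $F_i(x)=F(x,\tau_i(x))$. If the summands are small enough then:
\begin{itemize}
\item $F_0=f$ and $F_m(L)\subset W$;
\item $F_{i+1}=F_i$ outside a compact set $S_i\subset V\setminus A$; and
\item $F_i(S_i)\cup F_{i+1}(S_i)$ lies in the domain $C_i$ of a chart whose image is an open ball in $\R^{2n}$.
\end{itemize}
We identify $C_i$ with this ball, and we fix a metric $d$ on $M$.

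\begin{claim}\label{follow}
For each $i\in\{0,\ldots,m\}$ and each $\ep>0$ there is a sheet $(K_i,h_i)$ such that $K_i\subset\Int L$, $h_i=f$ near $A$, $d(h_i,F_i)<\ep$ on $K_i$, and $(K,f)\prec(K_i,h_i)$.
\end{claim}

The claim implies the proposition. Indeed, for small $\ep$ the map $h_m$ sends a neighborhood $N'$ of $K_m$ into $W$. The relation $(K,f)\prec(K_m,h_m)$ provides a map $r\co\Op(K)\to N'$, and we may take $j=h_m\circ r$, since the $f$-structure is the given structure of $V$.

We prove the claim by induction, starting from $(K_0,h_0)=(K,f)$. Fix a compact neighborhood $S^+\subset V\setminus A$ of $S_i$ that is mapped into $C_i$ by both $F_i$ and $F_{i+1}$. Given $\ep$, let $\eta\in(0,1)$ be small compared to $\ep$ and to the distance from $F_i(S^+)\cup F_{i+1}(S^+)$ to the boundary of the ball. Use the inductive hypothesis to choose $(K_i,h_i)$, with $h_i$ defined on an open set $O\subset\Int L$, so that $d(h_i,F_i)<\eta$ on $O$, and so that on
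\[ \Omega=O\cap\Int S^+ \]
the map $h_i$ takes values in $C_i$ and satisfies $|h_i-F_i|<\eta$. Give $\Omega$ the smooth structure and the flat metric pulled back by $h_i$.

Let $K^+\subset O$ be a compact neighborhood of $K_i$. The continuous map $F_{i+1}-F_i\co\Omega\to\R^{2n}$ vanishes outside $S_i$, and $K^+\cap S_i$ is a compact subset of $\Omega$. So there is a compactly supported smooth map $v\co\Omega\to\R^{2n}$ with
\begin{equation}\label{vclose}
|v-(F_{i+1}-F_i)|<\eta\quad\text{on }K^+\cap\Omega.
\end{equation}
Choose a compact smooth domain $E\subset\Omega$ whose interior contains $\supp v$, and triangulate it finely. Apply Theorem \ref{holon} with $b=h_i+v$ and $\beta=dh_i$, and extend the resulting map by $h_i$ over $O\setminus E$. This yields a map $h'$ which, at the points of $E$ where it is defined, satisfies
\begin{equation}\label{hclose}
|h'-h_i-v|<\eta\qquad\text{and}\qquad|dh'-dh_i|<\eta.
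\end{equation}

The set where $h'$ is undefined consists of one compact subset of $\kappa(\sigma)$ for each open top-dimensional simplex $\sigma$. Since $\kappa(\sigma)$ is diffeomorphic to $\R^{2n}$, that subset lies in the interior of a smoothly embedded closed ball in $\kappa(\sigma)$. Let $\Delta_1,\ldots,\Delta_l$ be those of these disjoint balls that meet $K_i$. If the triangulation is fine and $\kappa$ is close to the identity, they are all contained in $K^+$. Put
\[ \hat K=K_i\cup\bigcup_\nu\Delta_\nu,\qquad K_{i+1}=\hat K\setminus\bigcup_\nu\Int\Delta_\nu. \]
Then $K_{i+1}\subset K^+$, and $h'$ is defined near $K_{i+1}$.

By (\ref{vclose}) and (\ref{hclose}) we have $|h'-F_{i+1}|<3\eta$ on $K_{i+1}\cap\Omega$. Outside $\Omega$ we have $h'=h_i$ and $F_{i+1}=F_i$. So if $\eta$ was chosen small enough, then near $K_{i+1}$ the map $h'$ sends points of $\Omega$ into $C_i$ and satisfies $d(h',F_{i+1})<\ep$. Near $K_{i+1}$, consider the maps given by $(1-t)h_i+th'$ on $\Omega$ and by $h_i$ outside $E$. On $\Omega$ they take values in the convex set $C_i$, and they are immersions there because $dh_i$ is an isometry and $|dh'-dh_i|<1$. Parts (c) and (b) of Lemma \ref{moves} now give
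\[ (K_i,h_i)\prec(\hat K,h_i)\prec(K_{i+1},h_i)\prec(K_{i+1},h'). \]
Since $E$ is compact and disjoint from $A$, we have $h'=f$ near $A$. Thus $h_{i+1}=h'$ completes the induction.
\end{proof}

To pass from compact subsets to all of $V$ we use an exhaustion of the following kind.

\begin{lemma}\label{exhaust}
Let $V$ be a connected noncompact manifold that is dominated by a compact set $Z$, and let $p\in V$. There are full compact sets $K_1,K_2,\ldots$ with union $V$ such that $Z\cup\{p\}\subset K_1$, $K_i\subset\Int K_{i+1}$, and for each $i$ the identity of $V$ is homotopic, relative to a neighborhood of $K_i$, to a map with image in $\Int K_{i+1}$.
\end{lemma}

\begin{proof}
Every compact subset of $V$ lies in a full compact set, namely its union with the relatively compact components of its complement. Let $G\co V\times[0,1]\to V$ be a homotopy from the identity to a map into $Z$. Choose an exhaustion by full compact sets, with $Z\cup\{p\}\subset K_1$, such that $G(K_i\times[0,1])\subset\Int K_{i+1}$. Then $K_i$ has a neighborhood $U$ with $G(U\times[0,1])\subset\Int K_{i+1}$. If $\chi\co V\to[0,1]$ is continuous, vanishes near $K_i$, and equals $1$ outside $U$, then $(x,t)\mapsto G(x,t\chi(x))$ is the desired homotopy.
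\end{proof}

\begin{proof}[Proof of Theorem \ref{immthm}]
Take the sets $K_i$ from Lemma \ref{exhaust}. Proposition \ref{compress}, with $A=\varnothing$ or $A=\{p\}$ as the case may be, gives a $C^0$-symplectic immersion $j_2\co\Op(K_2)\to W$. Applied to the identity map of $V$ with $A=K_i$, it also gives $C^0$-symplectic immersions
\[ r_i\co\Op(K_{i+2})\to\Int K_{i+1} \]
that are the identity near $K_i$. Define $j_{i+2}=j_{i+1}\circ r_i$ for $i\geq1$. Then $j_{i+2}=j_{i+1}$ near $K_i$, so the sequence $(j_i)$ is eventually constant near each compact set. Its limit is the required immersion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $W$ be the domain of the given chart, and let $B\subset W$ be a small closed coordinate ball around $p$. The inclusion $B\subset V$ is a cofibration and a homotopy equivalence, so $V$ strongly deformation retracts onto $B$. Theorem \ref{immthm}, applied to the identity of $V$, gives a $C^0$-symplectic immersion $V\to W$ that is the identity near $p$. Its composition with the chart is the desired immersion into $\R^{2n}$, and this pulls back the standard structure to a smoothing of $V$. To match a given smoothing near $p$, start from one of its Darboux charts.
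\end{proof}

\begin{proof}[Proof of Corollary \ref{closedcor}]
The manifolds to be smoothed in (i) and (ii) are contractible. In (iii), the complement $V$ of the skeleton is connected and noncompact, and it deformation retracts onto the $k$-skeleton of the dual cell structure. Hence $V$ is dominated by a compact set, and its inclusion in $M$ is null-homotopic. By Theorem \ref{immthm} there is a $C^0$-symplectic immersion of $V$ into a chart, which pulls back a smoothing. For (iv), apply Theorem \ref{immthm} to the identity of $M$, with $W$ the smoothable neighborhood.
\end{proof}

\section{Straightening symplectic homeomorphisms}\label{strsect}

Up to now we have used only that symplectic homeomorphisms form a pseudogroup containing the smooth symplectomorphisms. For uniqueness we will use the approximating embeddings as well. Let $U$ and $V'$ be smooth symplectic manifolds, and fix a compact set $K\subset U$ and a closed set $A\subset U$.

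\begin{dfn}\label{strdef}
Let $\psi\co U\to V'$ be a $C^0$-symplectic immersion.
\begin{itemize}
\item[(A)] We call $\psi$ \textbf{straightenable} if there are symplectic homeomorphisms $\Theta_k$ of $U$, all supported in one compact subset of $U\setminus A$ and converging uniformly to the identity, such that each $\psi\circ\Theta_k$ is smooth near $K$.
\item[(B)] We call $\psi$ \textbf{approximable} if on some neighborhood of $K$ it is a uniform limit of smooth symplectic immersions.
\end{itemize}
\end{dfn}

Each of these properties depends only on the restriction of $\psi$ to a neighborhood of $K$. In case (A), this is because $\Theta_k(K)$ lies in any given neighborhood of $K$ once $k$ is large.

\begin{lemma}\label{local}
Let $\psi\co U\to V'$ be a $C^0$-symplectic immersion. Let $P\subset U\setminus A$ be an open set on which $\psi$ is injective and is a uniform limit of smooth symplectic embeddings, and let $g$ be a symplectomorphism of $U$ with compact support in $P$. Then $\psi\circ g$ is straightenable if and only if $\psi$ is, and $\psi\circ g$ is approximable if and only if $\psi$ is.
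\end{lemma}

\begin{proof}
The hypotheses also hold for the pair $(\psi\circ g,g^{-1})$, so it suffices to pass from $\psi$ to $\psi\circ g$.

Let $a_k\co P\to V'$ be symplectic embeddings that converge uniformly to $\psi|_P$, and let $P'\subset P$ be a compact neighborhood of $\supp g$. Extend
\[ G_k=a_k\circ g\circ a_k^{-1}\qquad\text{and}\qquad G=\psi\circ g\circ(\psi|_P)^{-1} \]
by the identity to all of $V'$. Each $G_k$ is a smooth symplectomorphism with support $a_k(\supp g)$. For large $k$ this support lies in a fixed compact subset of $\psi(\Int P')$, and a degree argument shows that $a_k(P')\supset\psi(\supp g)$. It follows that $G_k\to G$ uniformly. Indeed, both maps are the identity outside $a_k(P')$, while for $x\in P'$ the points $G_k(a_k(x))=a_k(g(x))$ and $G(a_k(x))$ both converge to $\psi(g(x))$, uniformly in $x$.

For large $k$, define $g_k\co U\to U$ to be $(\psi|_P)^{-1}\circ G_k\circ\psi$ on $P$ and the identity elsewhere. These are symplectic homeomorphisms supported in $P'$, and they converge uniformly to $g$. We have
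\begin{equation}\label{swap}
\psi\circ g_k=G_k\circ\psi\quad\text{on }P,\qquad\psi\circ g_k=\psi\quad\text{on }U\setminus P'.
\end{equation}
Suppose that $\psi\circ\Theta_k$ is smooth near $K$, with $\Theta_k$ as in Definition \ref{strdef}(A). Since $G_k$ is smooth, (\ref{swap}) shows that
\[ \psi\circ g_k\circ\Theta_k=(\psi\circ g)\circ(g^{-1}\circ g_k\circ\Theta_k) \]
is also smooth near $K$. The maps $g^{-1}\circ g_k\circ\Theta_k$ converge uniformly to the identity and are supported in one compact subset of $U\setminus A$. So $\psi\circ g$ is straightenable.

Suppose instead that smooth symplectic immersions $b_k$ converge uniformly to $\psi$ on a neighborhood of $K$. For large $k$, the map $b_k$ sends no point of the frontier of $P'$ into $\supp G_k$. Hence the map that equals $G_k\circ b_k$ on $P'$ and $b_k$ elsewhere is a smooth symplectic immersion of that neighborhood. These maps converge uniformly to $\psi\circ g$.
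\end{proof}

\begin{prop}\label{slide}
Let $\phi\co V\to V'$ be a $C^0$-symplectic immersion of smooth symplectic manifolds, and let $j_t\co U\to V$ be an exact regular homotopy whose Hamiltonians vanish near $A$. Then $\phi\circ j_0$ is straightenable if and only if $\phi\circ j_1$ is, and the same holds for approximability.
\end{prop}

\begin{proof}
Put $\psi_t=\phi\circ j_t$. We show that each of the two properties of $\psi_t$ is locally constant in $t$, by the usual fragmentation of a short Hamiltonian isotopy (cf.\ \cite{Ban}).

Fix $t$ and a relatively compact neighborhood $U_1$ of $K$ in $U$. For $s$ near $t$ we have $j_s=j_t\circ\gamma_s$ on a neighborhood of $\bar U_1$, where $\gamma_s$ is a smooth path of symplectic embeddings with $\gamma_t=\mathrm{id}$. By exactness this path is generated by the functions $\tilde H_s=H_s\circ\gamma_s^{-1}$, which are defined on $U_1$. They vanish outside a closed subset $T$ of $U$ that is disjoint from $A$.

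Choose smooth functions $\chi_1,\ldots,\chi_l$ that sum to $1$ near $K\cap T$, where $\chi_\nu$ has compact support in an open set $P_\nu\subset U_1\setminus A$ on which $\psi_t$ is injective and is a uniform limit of smooth symplectic embeddings. Let $g^\nu$ be the flow, from time $t$ to time $s$, of the Hamiltonian $(\chi_1+\cdots+\chi_\nu)\tilde H$. Then $g^0=\mathrm{id}$, and if $s$ is close enough to $t$ the following hold:
\begin{itemize}
\item $g^l=\gamma_s$ near $K$, so that $\psi_t\circ g^l=\psi_s$ near $K$;
\item $(g^{\nu-1})^{-1}\circ g^\nu$ has compact support in a small neighborhood $P'_\nu\subset P_\nu$ of $\supp\chi_\nu$; and
\item $g^{\nu-1}(P'_\nu)\subset P_\nu$.
\end{itemize}
By the last item, $\psi_t\circ g^{\nu-1}$ is injective on $P'_\nu$ and is a uniform limit of smooth symplectic embeddings there. So Lemma \ref{local} shows that $\psi_t\circ g^{\nu-1}$ has either property if and only if $\psi_t\circ g^\nu$ does. Applying this for $\nu=1,\ldots,l$ and using the first item, we find that the same is true of $\psi_t$ and $\psi_s$.
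\end{proof}

\begin{cor}\label{relstr}
Let $\phi\co V\to V'$ be a symplectic homeomorphism of smooth symplectic manifolds that is smooth on an open set $W$. Let $K\subset V$ be compact, and let $A\subset V$ be closed and full. Suppose that the identity of $V$ is homotopic, relative to a neighborhood of $A$, to a map that sends $K$ into $W$. Then there are symplectic homeomorphisms $\Theta_k$ of $V$, all supported in one compact subset of $V\setminus A$ and converging uniformly to the identity, such that each $\phi\circ\Theta_k$ is smooth near $K$.
\end{cor}

\begin{proof}
The smooth case of Proposition \ref{compress} gives a neighborhood $U$ of $K$ and an exact regular homotopy $j_t\co U\to V$, with Hamiltonians vanishing near $A$, from the inclusion to a map into $W$. The map $\phi\circ j_1$ is smooth and hence straightenable. By Proposition \ref{slide}, $\phi|_U$ is straightenable, and we extend the resulting homeomorphisms of $U$ by the identity.
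\end{proof}

\begin{proof}[Proof of Theorem \ref{strthm}]
Let $Z$ be a dominating compact set near which $\phi$ is smooth, and take the sets $K_i$ from Lemma \ref{exhaust}. By Corollary \ref{relstr} with $A=\varnothing$, there is a symplectic homeomorphism $\phi_2\co V\to V'$ that is smooth near $K_2$ and satisfies $d(\phi_2,\phi)\leq\ep/2$ pointwise. Suppose that $i\geq1$ and that $\phi_{i+1}$ has been constructed and is smooth near $K_{i+1}$. Apply Corollary \ref{relstr} to it with $A=K_i$, $W=\Int K_{i+1}$ and $K=K_{i+2}$. We obtain a symplectic homeomorphism $\phi_{i+2}$ that is smooth near $K_{i+2}$, agrees with $\phi_{i+1}$ near $K_i$, and satisfies $d(\phi_{i+2},\phi_{i+1})\leq2^{-i-1}\ep$ pointwise.

The sequence $(\phi_i)$ is eventually constant near each compact set. Its limit $\Phi$ is therefore an injective smooth symplectic immersion, and $d(\Phi,\phi)\leq\ep$. Since $\phi$ is proper, $d$ is complete and $\ep<1$, the map $\Phi$ is proper as well. So its image is both open and closed in the connected manifold $V'$, and $\Phi$ is a symplectomorphism.
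\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
Regard the identity of $V$ as a symplectic homeomorphism $\phi$ from the first smoothing to the second. In (ii) it is smooth near the dominating set $\{p\}$, so Theorem \ref{strthm} applies.

For (iii), let $K_0\subset V$ be compact. Choose a compact neighborhood $K_1$ of $K_0$, and a compact neighborhood $K$ of $K_1$. Let $W$ be a neighborhood of $p$ on which $\phi$ is a uniform limit of smooth symplectic embeddings. By Proposition \ref{compress} with $A=\varnothing$, there is an exact regular homotopy $j_t$ from the inclusion of $\Op(K)$ to a map into $W$. Then $\phi\circ j_1$ is approximable. So Proposition \ref{slide} gives smooth symplectic immersions $b_k$ that converge uniformly to $\phi$ near $K$.

For large $k$ and every $y\in b_k(K_1)$, the degree of $b_k|_{\Int K}$ at $y$ equals that of the homeomorphism $\phi$, which is $\pm1$. Because $b_k$ is an orientation-preserving local diffeomorphism, this degree is the number of preimages of $y$ in $\Int K$. Hence $b_k$ is injective on $K_1$, and it embeds the neighborhood $\Int K_1$ of $K_0$ symplectically in the second smoothing.
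\end{proof}

\end{document}
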